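\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\sech}{sech}

\title[Minimizing cones in three dimensions]{The minimizing cones of a semilinear free boundary problem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-negative minimizers of the Alt--Phillips functional
$$\int(|\nabla u|^2+2\lambda u^p)\,dx,\qquad \lambda>0,\quad 0<p<1.$$
In three dimensions and for $p$ close to $1$, we find all homogeneous global minimizers. Up to rotations there are exactly three: the half-space solution, the radial solution, and a new one which vanishes on a solid double cone of aperture comparable to $\exp(-\pi/(4\sqrt{1-p}))$. Hence the free boundary has exactly two kinds of singular points.
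\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
Let $0<p<1$ and $\lambda^\pm>0$. In the plane, minimizers of
$$\int\big(|\nabla u|^2+2\lambda^+(u^+)^p+2\lambda^-(u^-)^p\big)\,dx$$
have $C^1$ free boundaries, in the interior \cite{AP,LP} and, by the work of Bazarganzadeh and Lindgren \cite{BL}, up to a flat fixed boundary on which they vanish. These results rest on a complete list of the homogeneous global minimizers. In three dimensions singular one-phase points do occur \cite{SY1}. Our aim is to find all of their blow-ups.

Near a one-phase point we may assume $u\ge0$. After multiplying $u$ by a constant, the energy becomes
\begin{equation}\label{eq:E}
E(u)=\int\big(|\nabla u|^2+\beta^2u^p\big)\,dx,\qquad \beta=\frac2{2-p},
\end{equation}
with Euler--Lagrange equation
\begin{equation}\label{eq:EL}
\Delta u=\beta(\beta-1)u^{p-1}\quad\text{in }\Omega=\{u>0\}.
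\end{equation}
We write $K=\{u=0\}$, $\Gamma=\partial\Omega$, $\rho=(x_1^2+x_2^2)^{1/2}$ and
$$w=u^{1/\beta},\qquad \delta=2-\beta=\beta(1-p).$$

\begin{definition}
A \emph{cone} is a function $u\ge0$, $u\not\equiv0$, on $\R^3$ which is homogeneous of degree $\beta$, solves \eqref{eq:EL}, and for which $w$ is Lipschitz. It is \emph{minimizing} if it minimizes $E$ in every ball for its own boundary values. It is \emph{stable} if
\begin{equation}\label{eq:stab}
\delta(1-\delta)\int\frac{\varphi^2}{w^2}\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{definition}

No regularity of $\Gamma$ is assumed. By \cite{P,AP,W}, every blow-up $\lim r_j^{-\beta}u(x_0+r_jx)$ of a minimizer at $x_0\in\Gamma$ is a minimizing cone. Minimizing cones are stable, since \eqref{eq:stab} says that the second variation is non-negative.

\begin{theorem}\label{thm:main}
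There is $p_0<1$ such that for $p_0<p<1$ there are, up to rotations, exactly three minimizing cones in $\R^3$:
\begin{enumerate}
\item the half-space solution $(x_1^+)^\beta$;
\item the radial solution $\big(\frac{\beta-1}{\beta+1}\big)^{\beta/2}|x|^\beta$;
\item a cone $U=U(\rho,|x_3|)$ whose zero set is the solid double cone $\{\rho\le|x|\sin\theta_p\}$, where, for an absolute constant $C$,
$$C^{-1}\le\theta_p\exp\Big(\frac{\pi}{4\sqrt{1-p}}\Big)\le C.$$
\end{enumerate}
Every other stable cone is a rotation of $|x_1|^\beta$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $p_0<p<1$ and let $u\ge0$ minimize \eqref{eq:E} in $B_1\subset\R^3$. At each $x_0\in\Gamma\cap B_1$ exactly one of the following holds, and each case occurs.
\begin{enumerate}
\item $\Gamma$ is a $C^1$ surface near $x_0$, and $K$ has density $1/2$ at $x_0$.
\item $x_0$ is an isolated zero of $u$, and the blow-up is the radial solution.
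\item Every blow-up at $x_0$ is a rotation of $U$, $K$ has density $1-\cos\theta_p$ at $x_0$, and $\Gamma$ is a $C^1$ surface in a punctured neighborhood of $x_0$.
\end{enumerate}
\end{corollary}

\begin{remark}
The number $p_0$ comes from compactness and is not explicit. We do not treat sign-changing cones, and we do not claim that the axis of the blow-up in case (3) is unique.
\end{remark}

\subsection{Known results}
For $p=1$, the obstacle problem, the energy is convex and the cones are the half-space solutions and a continuum of quadratic polynomials \cite{C}. For $p=0$, Alt and Caffarelli \cite{AC} found a solution in $\R^3$ vanishing on a double cone, but all minimizing cones in $\R^3$ are flat \cite{CJK}. The analogous double cone first becomes minimizing in dimension seven \cite{CJK,DJ}.

For $0<p<1$, minimizing cones in the plane are flat \cite{AP}. Karakhanyan and Sanz-Perela \cite{KS} excluded axially symmetric stable cones in a range of low dimensions when $p<2/3$. Fern\'andez-Real \cite{F} proved that minimizing cones in $\R^3$ are flat for $p\le2/3$, so Theorem \ref{thm:main} cannot hold for all $p$.

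For $p$ near $1$, Savin and Yu \cite{SY1} proved that the radial solution is minimizing in dimensions $n\ge3$; the exact range was found by Carducci and Tortone \cite{CT}. For $n\ge4$, Savin and Yu also constructed a minimizing double cone, whose aperture is comparable to a power of $1-p$. It bifurcates from the cylinder over the radial solution in $\R^{n-1}$, which is itself minimizing. For $n=3$ that cylinder is unstable for every $p<1$. Theorem \ref{thm:main} shows that opening an exponentially thin zero set around its axis nevertheless produces a minimizer.

The closest result to our classification is \cite{SY2}: as $p\to1$, minimizing cones can accumulate only at half-space solutions and at polynomials that are radial in a subspace. This leaves open which cones lie near those limits, and that is the question we answer in $\R^3$. We know of no earlier complete list of minimizing cones, for any $p\in[0,1)$, in a dimension where singular ones exist.

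\subsection{Organization of the paper}
\begin{itemize}
\item Section 2 relates cones to the obstacle problem.
\item Section 3 contains a maximum principle and the list of the four possible limits as $p\to1$.
\item Section 4 shows that three of these limits are rigid.
\item Section 5 shows that stable cones near the fourth are axially symmetric.
\item Section 6 classifies these cones and constructs $U$.
\item Section 7 proves that $U$ is minimizing.
\item Section 8 completes the proofs of the main results.
\end{itemize}

\section{Cones and their limits}

Let $S$ be the unit sphere, $\Delta_S$ its Laplacian and $\HH$ the space of harmonic quadratic forms. The symbol $\nabla$ denotes the gradient in $\R^3$. For a cone we put
$$v=w^2/2,\qquad G=(1-|\nabla w|^2)\chi_\Omega,\qquad \mu=\chi_K+\delta G.$$
Then \eqref{eq:EL} reads $w\Delta w=(1-\delta)G$. We always assume $\delta\le1/20$. The use of $v$ and of \eqref{eq:orth} below comes from \cite{SY2}, and the gradient bound is proved as in \cite{F}.

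\begin{lemma}\label{lem:basic}
Every cone satisfies $0\le G\le1$ and $\Delta v=1-\mu$ in $\R^3$. Moreover,
\begin{equation}\label{eq:orth}
\int_S\mu Y=0\qquad\text{for all }Y\in\HH,
\end{equation}
and each component of $\Omega\cap S$ contains a point where $v\ge1/12$.
\end{lemma}

\begin{proof}
Suppose that $N=|\nabla w|^2$ has supremum larger than $1$, approached at points $z_k\in\Omega$. A subsequence of $w(z_k+w(z_k)x)/w(z_k)$ converges smoothly near $0$ to a solution with $w(0)=1$ for which $N$ is maximal at $0$. At that point the equation gives $\Delta N\ge2(1-\delta)N(N-1)>0$, a contradiction.

In $\Omega$ we have $\Delta v=1-\delta G$. Since $|\nabla v|\le w$, cutting off a test function between the levels $w=s$ and $w=2s$ produces an error controlled by the local measure of $\{s<w<2s\}$, which tends to $0$. So $\Delta v=1-\mu$ in $\R^3$, that is, $\Delta_Sv+6v=1-\mu$. This gives \eqref{eq:orth}. At a maximum point of $v$ in a component it gives $6v\ge1-\delta$.
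\end{proof}

In Sections 2--6 we work with sequences of cones for which $\delta\to0$. We omit the index and pass to subsequences freely. Assertions are meant for all sufficiently late terms, and $c,C$ do not depend on the term.

Put $v_{z,r}(x)=v(z+rx)/r^2$, where $z$ and $r$ may vary along the sequence, and assume $w(z)\le Cr$. By Lemma \ref{lem:basic}, $v_{z,r}$ converges in $C^1_{\rm loc}$ and weakly in $W^{2,q}_{\rm loc}$, $q<\infty$, to a function $V$ of at most quadratic growth with
$$V\ge0,\qquad\Delta V=\chi_{\{V>0\}}.$$
The rescaled functions $\chi_K$ converge weakly to $1-\Delta V=\chi_{\{V=0\}}$. The rescaled functions $G$ converge locally uniformly in $\{V>0\}$ to
$$G_V=1-|\nabla V|^2/(2V).$$
If $z\in\Omega$, the maximum principle gives $\sup_{B_s(z)}v\ge s^2/12$ for all $s$, so $0\in\overline{\{V>0\}}$.

We use the following classical facts about such global solutions $V\not\equiv0$; see \cite{C,PSU}.
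\begin{itemize}
\item[(O1)] $V$ is convex. If it is homogeneous, it is $\frac12((x\cdot e)^+)^2$ with $|e|=1$ or a quadratic form.
\item[(O2)] If $\{V=0\}$ has interior points, it has density $1/2$ at each of its boundary points. If it has positive density at infinity, then $V$ is a translate of a half-space solution.
\item[(O3)] If $V$ is a solution in $\R^2$ and $V=|x|^2/4+o(|x|^2)$ at infinity, then $V$ is radial about some point.
\end{itemize}
To see (O3), note that the zero set is bounded. By Liouville's theorem, after a translation $V=|x|^2/4+c_1\log|x|+c_2+o(1)$. The comparison principle then shows that $V$ coincides with its rotations.

Finally, test \eqref{eq:stab} with $|x|^{-1/2}\varphi(x/|x|)$ times a slowly varying cutoff in $\log|x|$. This shows that stable cones satisfy
\begin{equation}\label{eq:stabS}
\delta(1-\delta)\int_S\frac{\varphi^2}{w^2}\le\int_S\Big(|\nabla_S\varphi|^2+\frac{\varphi^2}4\Big)
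\end{equation}
for Lipschitz $\varphi$ with compact support in $\Omega\cap S$.

\section{Technical tools}

\subsection{The maximum principle near the free boundary}
The first lemma is a form of Caffarelli's alternative; compare \cite{C,B}.

\begin{lemma}\label{lem:thick}
Suppose that $z\in\Omega$, $w(z)/r\to0$ and $v_{z,r}\to V$, where $\{V=0\}$ has interior points. Then $G(z)\to0$.
\end{lemma}

\begin{proof}
The origin is a free boundary point of $V$. By (O2), after multiplying $r$ by a small constant, $\{V=0\}$ fills more than one third of every ball $B_s$ with $s\le1$. The ball of radius $w(z)$ about $z$ does not meet $K$. Hence there is a largest $s<r$ with $|K\cap B_s(z)|=|B_s|/4$, and it satisfies $s\ge w(z)$ and $s/r\to0$.

Let $\widetilde V=\lim v_{z,s}$. Its zero set fills at least a quarter of $B_R$ for all $R\ge1$, and exactly a quarter of $B_1$. By (O2), $\widetilde V$ is a translated half-space solution with $\widetilde V(0)>0$. Thus $G(z)\to G_{\widetilde V}(0)=0$.
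\end{proof}

By a \emph{Jacobi field} we mean the restriction to $S$ of a derivative $\partial_eu$, or of $Xu$ for an infinitesimal rotation $X=(e\times x)\cdot\nabla$. A Jacobi field $\varphi$ is continuous, is bounded by a multiple of $w^{1-\delta}$, and solves
\begin{equation}\label{eq:jac}
\mathcal L\varphi:=\Delta_S\varphi+\Big(\frac{\delta(1-\delta)}{w^2}+\lambda\Big)\varphi=0\quad\text{in }\Omega\cap S,
\end{equation}
with $\lambda=\beta(\beta-1)$ in the first case and $\lambda=\beta(\beta+1)=6-5\delta+\delta^2$ in the second.

\begin{lemma}[Maximum principle]\label{lem:mp}
Let $\varphi$ be a Jacobi field. Then $\varphi/\sqrt w$ tends to $0$ at $\Gamma$. It has no positive local maximum and no negative local minimum at a point of $\Omega\cap S$ where $G\le1/10$ and $w\le1/10$.
\end{lemma}

\begin{proof}
The first claim holds because $1-\delta>1/2$. The second holds because, at such a point,
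$$w^{3/2}\mathcal L\sqrt w=\frac{(1-\delta)G}2-\frac{1-G}4+\delta(1-\delta)+\Big(\lambda-\frac34\Big)w^2<0.\qedhere$$
\end{proof}

\subsection{The possible limits}
Let $P_k=(x_1^2+\dots+x_k^2)/(2k)$. We need the following inequality of Savin and Yu \cite[Lemma 1.3]{SY2}. If $P\ge0$ is a quadratic form with $\Delta P=1$, then
\begin{equation}\label{eq:SY}
I(P):=\int_SG_P\Big(P-\frac16\Big)\le0,
\end{equation}
with equality only for rotations of $P_1,P_2,P_3$.

On $S$ we write $v=P+\psi$, where $P$ is a quadratic form with $\Delta P=1$ and $\psi$ is orthogonal to $\HH$. Then $\Delta_S\psi+6\psi=-\mu$, so
\begin{equation}\label{eq:psi}
\|\psi\|_{W^{1,1}(S)}\le C\|\mu\|_{L^1(S)},\qquad\|\psi\|_{C^1(S)}\le C_q\|\mu\|_{L^q(S)}\quad(q>2).
\end{equation}
The next lemma is the concentration theorem of \cite{SY2}, with an additional bound on $K$.

\begin{lemma}\label{lem:conc}
If $v$ converges to a quadratic form, then this form is a rotation of $P_1$, $P_2$ or $P_3$, and $|K\cap S|\le C\delta^{13/12}$.
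\end{lemma}

\begin{proof}
Let $V$ be the limit. On $K\cap S$ we have $V-1/6\le-1/7$, so \eqref{eq:orth} with $Y=V-|x|^2/6$ gives $|K\cap S|\le C\delta$. Thus $\|\psi\|_{C^1}\le C\delta^{1/3}$. As $v\ge0$, there is a quadratic form $\widetilde P\ge0$ with $\Delta\widetilde P=1$ and $\|v-\widetilde P\|_{C^1(S)}\le C\delta^{1/3}$.

Where $\widetilde P\ge\delta^{1/6}$ we have $|G-G_{\widetilde P}|\le C\delta^{1/6}$, and the rest of $S$ has area at most $C\delta^{1/12}$. Now \eqref{eq:orth} with $Y=\widetilde P-|x|^2/6$ yields
$$\tfrac17|K\cap S|-\delta I(\widetilde P)\le C\delta^{13/12}.$$
Both terms on the left are non-negative. This gives the bound, and $I(V)=0$ by bounded convergence.
\end{proof}

\section{Three rigid limits}

Stability is not needed in this section.

\begin{proposition}\label{prop:rigid}
If $v$ converges to $\frac12(x_1^+)^2$, to $P_3$ or to $P_1$, then $u$ is, respectively, a rotation of $(x_1^+)^\beta$, the radial solution, or a rotation of $|x_1|^\beta$.
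\end{proposition}

\begin{proof}
\noindent{\bf Case 1: $v\to\frac12(x_1^+)^2$.} By Lemma \ref{lem:thick} and the $C^1$ convergence, $\sup_SG\to0$. By the last part of Lemma \ref{lem:basic}, $\Omega\cap S$ is connected. On $S'=S\cap\{w\ge1/10\}$ we have $\partial_1u>0$.

Given $e$, put $t=\max_{S'}\partial_eu/\partial_1u$. The Jacobi field $t\partial_1u-\partial_eu$ is non-negative on $S'$ and vanishes at some point of $S'$. It is non-negative on $S$ by Lemma \ref{lem:mp}, and therefore zero by the strong maximum principle. So $u$ depends on one variable only, and the claim follows.

\medskip\noindent{\bf Case 2: $v\to P_3$.} Here $w^2\to1/3$ uniformly on $S$. By \eqref{eq:jac}, $\varphi=Xu$ solves $-\Delta_S\varphi=h\varphi$ on $S$, with $h=6-2\delta+o(\delta)\in(2,6)$. Let $\varphi_1$ be its projection on the harmonics of degree at most one, and $\varphi_2=\varphi-\varphi_1$. Testing with $\varphi_2-\varphi_1$ gives
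$$\int_S(6-h)\varphi_2^2\le\int_S(2-h)\varphi_1^2,$$
so $\varphi=0$. Hence $u$ is radial, and \eqref{eq:EL} determines the coefficient.

\medskip\noindent{\bf Case 3: $v\to P_1$.} Rotate so that $P=\frac12\sum a_ix_i^2$ with $a_1\to1$. Put $a=\max(|a_2|,|a_3|)$ and $m=\int_S\mu$. If $m=0$, then $v=P$ and $G_P=0$, which forces $v=P_1$.

Suppose $m>0$. On $S\cap\{|x_1|\ge1/2\}$, $G$ is a smooth function of $(v,\nabla_Sv)$ which vanishes for $v=P_1$. By \eqref{eq:orth} and \eqref{eq:psi},
$$\frac m3=\int_S\mu x_1^2\le\frac m4+\delta\int_{S\cap\{|x_1|\ge1/2\}}G\le\frac m4+C\delta(a+m).$$
Thus $m\le C\delta a$. Consequently $(v-P_1)/a\to\frac12\sum b_ix_i^2$ in $W^{1,1}(S)$, with $\max(|b_2|,|b_3|)=1$. Along a subsequence,
$$\frac Ga=\frac{2v-|\nabla v|^2}{2av}\longrightarrow\frac{b_2x_2^2+b_3x_3^2}{x_1^2}-b_1\quad\text{a.e. on }S.$$
The limit is not integrable. But $G\ge0$ and $\int_SG/a\le m/(\delta a)\le C$, which contradicts Fatou's lemma.
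\end{proof}

\section{Axial symmetry}

In this section the cones are stable and $v\to P_2=\rho^2/4$.

\subsection{Behavior near the poles}
Let $S^\pm=S\cap\{\pm x_3\ge0\}$, let $z^\pm$ be a minimum point of $v$ on $S^\pm$, and set
$$\e^\pm=\max\{w(z^\pm),\operatorname{diam}(K\cap S^\pm)\},$$
where $\operatorname{diam}\emptyset=0$. Then $z^\pm\to\pm e_3$ and $\e^\pm\to0$.

We have $\e^\pm>0$. Otherwise $z^\pm$ would be an isolated zero on $S$ with $w\le|x-z^\pm|$. Then \eqref{eq:stabS} would give Hardy's inequality in a punctured disc, which is false in two dimensions.

We have no a priori lower bound on $\e^\pm$, so we must control $v$ over arbitrarily many scales. To do so we follow its quadratic part from scale to scale, an idea used for the unstable obstacle problem in \cite{ASW}.

\begin{lemma}\label{lem:core}
Let $(z,\e)$ be one of the pairs $(z^\pm,\e^\pm)$, and rotate so that $z=e_3$.
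\begin{enumerate}
\item For each $\eta>0$ there is $\Lambda$ such that $|2w^2/\rho^2-1|\le\eta$ on $S^+\cap\{\rho\ge\Lambda\e\}$.
\item $v_{z,\e}$ converges to a function $V(x_1,x_2)$. If $w(z)>0$, then $V=\frac12+\frac14\rho^2$. If $w(z)=0$, the zero set of $V$ in $\R^2$ is a disc of positive radius.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity, any limit $V$ of $v_{z,r}$ with $r\to0$ is independent of $x_3$. If also $\e/r\to0$, then $V(0)=0$ and the rescaled sets $K$ shrink to the axis, so $\Delta V=1$. By Liouville's theorem, after a rotation about the axis,
\begin{equation}\label{eq:inter}
V=\tfrac12(a_1x_1^2+a_2x_2^2),\qquad a_1\ge a_2\ge0,\quad a_1+a_2=1.
\end{equation}
We claim that $a_1=a_2$. Put $Y=(x_1+ix_2)^2$ and
$$b(r)=\frac1{|B_r|}\int_{B_r(z)}(v_{11}-v_{22}+2iv_{12}).$$
If $f(r)$ is the mean of $v(z+rx)Y(x)$ over $S$, the divergence theorem gives $b=3(f'/r+3f/r^2)$. Hence, for a.e. $r$,
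\begin{equation}\label{eq:drift}
rb'=3\Big(f''+\frac{2f'}r-\frac{6f}{r^2}\Big)=-\frac3{4\pi}\int_S\mu(z+rx)Y(x).
\end{equation}
For $r\le1/2$, the part $\chi_K$ of $\mu$ contributes at most $C\e^2/r^2$, since $|Y|\le C\e^2/r^2$ there.

For the form \eqref{eq:inter} we have $b=a_1-a_2$ and $G_V=a_1a_2\rho^2/(a_1x_1^2+a_2x_2^2)$. If $0<b<1$, then $G_V$ is a strictly decreasing function of $(x_1^2-x_2^2)/\rho^2$, so
$$\operatorname{Re}\Big(\bar b\int_SG_VY\Big)<0.$$
This inequality is invariant under rotations about the axis.

Fix $\eta\in(0,1/4)$. By compactness and \eqref{eq:drift}, if $\Lambda$ is large, then
$$r\frac{d|b|}{dr}\ge-C\frac{\e^2}{r^2}\quad\text{whenever }\Lambda\e\le r\le\Lambda^{-1}\text{ and }\eta\le|b(r)|\le\frac12.$$
Also $b(\Lambda^{-1})\to0$, because $v\to P_2$. Integrating downwards from $r=\Lambda^{-1}$, we find $|b|\le\eta+C\Lambda^{-2}\le2\eta$ on $[\Lambda\e,\Lambda^{-1}]$. This proves the claim.

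If (1) failed, it would fail at points with $\rho/\e\to\infty$. If $\rho\to0$ at these points, this contradicts the claim with $r=\rho$. Otherwise it contradicts $v\to P_2$.

By (1) and (O3), the limit of $v_{z,\e}$ is radial about some point of $\R^2$. If $w(z)>0$, its minimum is $V(0)=1/2$, which determines it. If $w(z)=0$, its zero set is convex and contains two points at distance one.
\end{proof}

\subsection{The symmetry result}
The weighted blow-up argument in Step 1 below is a standard device in gluing theory; see for instance \cite{PR}.

\begin{proposition}\label{prop:sym}
There is an infinitesimal rotation $X\ne0$ with $Xu\equiv0$.
\end{proposition}

\begin{proof}
Rotate so that $P$ is diagonal, with its smallest eigenvalue in the direction $e_3$. The infinitesimal rotations form a three-dimensional space, so we can choose $X\neq0$ such that $\varphi=Xu$ is orthogonal on $S$ to $x_1x_3$ and $x_2x_3$. Assume $\varphi\not\equiv0$. Put
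$$d(x)=\min_\pm\,(\e^\pm+|x-z^\pm|),\qquad\nu=1/20,$$
and normalize so that $\max_Sd^\nu|\varphi|=1$. Let the maximum be attained at $\bar x$.

\medskip\noindent{\bf Step 1: $d(\bar x)\ge c$.} Suppose that $r=d(\bar x)\to0$, and let $(z,\e)$ be the pair with $z$ near $\bar x$.

If $\e/r\to0$, dilate $S$ about $z$ by the factor $1/r$. By Lemma \ref{lem:core}(1) and \eqref{eq:jac}, $r^\nu\varphi$ converges to a non-zero harmonic function on $\R^2\setminus\{0\}$ bounded by $|x|^{-\nu}$. The singularity is removable, so this contradicts Liouville's theorem.

If $\e/r\ge c$, dilate by $1/\e$. Then $\e^\nu\varphi$ converges to a harmonic function in $\{V>0\}\subset\R^2$ which tends to $0$ at infinity, with $V$ as in Lemma \ref{lem:core}(2). If $V>0$ everywhere, this function is non-zero and we again have a contradiction. Otherwise, Lemmas \ref{lem:thick} and \ref{lem:core} provide $c_1>0$ such that $G\le1/10$ on the part of $\{0<w\le c_1\e\}$ in the hemisphere containing $z$. On this set Lemma \ref{lem:mp} gives
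$$\e^\nu|\varphi|\le\big(w/(c_1\e)\big)^{1/2}.$$
It follows that $w(\bar x)\ge c\e$, so the limit is non-zero, and that the limit vanishes on the circle $\partial\{V>0\}$. This contradicts the maximum principle.

\medskip\noindent{\bf Step 2: The limit of $\varphi$.} By Step 1, $\varphi$ converges away from the poles, and in $L^1(S)$, to a function $Y\not\equiv0$ with $\Delta_SY+6Y=0$ and $|Y|\le C\rho^{-\nu}$. The singularities are removable, so $Y\in\HH$.

The orthogonal projection $\Pi$ on $\HH$ commutes with $X$, and therefore $\int_S\varphi\,\Pi u=0$. Moreover $\Pi u$ tends to a non-zero multiple of $3x_3^2-1$. Thus $Y$ is orthogonal to this function, to $x_1x_3$ and to $x_2x_3$. It is therefore a combination of $x_1^2-x_2^2$ and $x_1x_2$.

\medskip\noindent{\bf Step 3: Conclusion.} Let $\sigma=\delta^{13/25}$. Lemma \ref{lem:conc} and \eqref{eq:psi} with $q=25/12$ give $\|\psi\|_{C^1}\le C\sigma$. Since $\nabla_Sv(z^\pm)=0$, we get $|z^\pm\mp e_3|\le C\sigma$. Since $v(\pm e_3)\ge0$, we get $v\ge\rho^2/5-C\sigma\rho$ on $S$. So for a large constant $C_1$,
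$$w\ge\rho/2\quad\text{and}\quad d\ge\rho/2\qquad\text{on }S\cap\{\rho\ge C_1\sigma\}.$$
Let $\chi$ be a standard cutoff, equal to $0$ for $\rho\le C_1\sigma$ and to $1$ for $\rho\ge2C_1\sigma$. As $Y$ vanishes to second order at the poles, $(\Delta_S+6)(\chi Y)$ is bounded and supported in $\{C_1\sigma\le\rho\le2C_1\sigma\}$. Testing \eqref{eq:jac} with $\chi Y$ gives
$$\delta\int_S\Big(\frac{1-\delta}{w^2}-5+\delta\Big)\varphi\chi Y=O(\sigma^{2-\nu})=o(\delta),$$
because $\frac{13}{25}\cdot\frac{39}{20}>1$. By dominated convergence, $2\int_SY^2/\rho^2=5\int_SY^2$. However,
$$\frac{\int_SY^2/\rho^2}{\int_SY^2}=\frac{\int_S\rho^2}{\int_S\rho^4}=\frac54,$$
a contradiction.
\end{proof}

Since $v\to P_2$, the axis of symmetry tends to the $x_3$-axis, and we rotate so that the two coincide. By Lemma \ref{lem:basic}, $\Omega\cap S$ is connected. As $\e^\pm>0$, each set $K\cap S^\pm$ is either empty or a polar cap of positive radius.

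\section{Axially symmetric cones}

\subsection{The ordinary differential equation}
On $S$ we use the conformal coordinate $t$ given by $x_3=\tanh t$, $\rho=\sech t$. Put
$$\alpha^2=\frac p2=\frac{\beta-1}\beta,\qquad\omega^2=\beta\delta=\beta^2(1-p).$$
The function $(\alpha\rho)^\beta$ is the cylindrical solution of \eqref{eq:EL}. Writing
$$u=(\alpha\sech t)^\beta y(t),\qquad\xi=(\sech t)^\beta(y-1),$$
we turn \eqref{eq:EL} into
\begin{equation}\label{eq:y}
y''-2\beta\tanh t\;y'=\beta^2(y^{p-1}-y).
\end{equation}
Equivalently,
\begin{equation}\label{eq:xi}
\xi''+(6\sech^2t+g)\xi=0,
\end{equation}
where
$$g=Q(y)-(5\delta-\delta^2)\sech^2t,\qquad Q(y)=\beta^2\frac{1-y^{p-1}}{y-1},\qquad Q(1)=\omega^2.$$
We study the half-line $t\le0$; the other hemisphere is reduced to it by reflection. Given $L$, we write
$$\tau=t+L,\qquad\kappa=(\sech L)^\beta.$$

\begin{lemma}[Solutions with a cap]\label{lem:shoot}
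For small $\delta$ and large $L$, equation \eqref{eq:y} has a unique positive solution $y=y_L$ on $(-L,0]$ with $y(-L)=y'(-L)=0$. It has the following properties as $\delta\to0$ and $L\to\infty$.
\begin{enumerate}
\item $c\min(\tau,1)^\beta\le y\le C$.
\item For each $\eta>0$ there is $T$ such that $|y-1|\le\eta$ for $T\le\tau\le L$.
\item For $\tau\ge1$ the solution is $C^1$ in $L$. With $\zeta=\partial_L\xi$, taken at fixed $t$, we have $(\xi,\xi',\zeta,\zeta')/\kappa\to(-3,-2,4,4)$ at $\tau=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The energy $H=\frac12y'^2+\beta^2(\frac12y^2-\frac1py^p)$ vanishes at $-L$, and $H'=2\beta\tanh t\;y'^2\le0$. Any solution is convex and increasing near $-L$. There we may write $y'=y^{p/2}k(y)$, and the problem becomes
\begin{gather*}
k(y)^2=\frac{2\beta^2}p-\beta^2y^{2-p}-4\beta y^{-p}\int_0^y\tanh(L-\tau(s))\,s^{p/2}k(s)\,ds,\\
\tau(y)=\int_0^y\frac{ds}{s^{p/2}k(s)}.
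\end{gather*}
For a small absolute constant $y_*$, any solution satisfies $2\le k\le4$ on $[0,y_*]$. On the continuous functions with these bounds the system defines a uniform contraction. It depends continuously on $p$ and smoothly on $L$, with $L$-derivative $O(e^{-2L})$.

Beyond the level $y_*$ the equation is regular. In the variable $\tau$ its coefficients also have $L$-derivative $O(e^{-2L})$ on bounded intervals. Thus $y$ tends, locally in $\tau$, to the solution
$$y_\infty=1-(1+2\tau)e^{-2\tau}\quad\text{of}\quad y''+4y'+4(y-1)=0,$$
and $\partial_Ly\to y_\infty'$ in $C^1$ near $\tau=1$. Hence $\xi/\kappa\to-(1+2\tau)$ and $\zeta/\kappa\to4\tau$ there, which is (3).

In the limit, $H$ is negative for $\tau>0$ and tends to its minimum value as $\tau\to\infty$. Since $H$ is non-increasing up to $t=0$, the solution exists up to $t=0$ and satisfies (1) and (2).
\end{proof}

For the stable cones of Section 5, a hemisphere with a cap is described by some $y_L$, with $L\to\infty$. By (1), $0<Q\le C\delta(1+\tau^{-1/2})$.

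For a hemisphere without a cap, define $L$ by $\xi(-\infty)=\kappa$. Again $L\to\infty$. The minimum of $v$ is at the pole, because $\Delta_Sv>0$ nearby. Lemma \ref{lem:core} then gives, uniformly for $t\le0$,
$$y^{2/\beta}=(1+o(1))\Big(1+\frac{\cosh^2t}{\cosh^2L}\Big).$$
So property (2) holds in this case too, and $0<Q\le C\delta\min(1,e^\tau)$. In both cases,
\begin{equation}\label{eq:g}
\int_{-L}^0|g-\omega^2|\,dt=o(\delta L).
\end{equation}

\subsection{From the pole to the equator}
For $g=0$, equation \eqref{eq:xi} is solved by the Legendre functions
$$F=\tfrac12(3\tanh^2t-1),\qquad Z=tF-\tfrac32\tanh t,\qquad FZ'-F'Z=1.$$
For any function $\xi$ we define $A,B$ by $\xi=AF+BZ$ and $\xi'=AF'+BZ'$, and we write $[\xi]=(A,LB)$. Thus $A=Z'\xi-Z\xi'$ and $B=F\xi'-F'\xi$. In particular,
\begin{equation}\label{eq:AB0}
A(0)=-2\xi(0),\qquad B(0)=-\xi'(0)/2.
\end{equation}

\begin{lemma}\label{lem:transfer}
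Let $L\to\infty$, $\omega L\to\ell<\infty$ and $t_0\in[-L,1-L]$. Let $\xi$ solve \eqref{eq:xi} on $[t_0,0]$, for any $g$ with $\int_{t_0}^0|g-\omega^2|=o(\delta L)$. If $[\xi](t_0)$ converges, then
$$[\xi](Ls)\to\big(f(s)-sf'(s),f'(s)\big)$$
uniformly, where $f''+\ell^2f=0$ on $[-1,0]$.
\end{lemma}

\begin{proof}
We have $A'=gZ\xi$ and $B'=-gF\xi$. In the variable $s=t/L$ this reads
$$\frac{d[\xi]}{ds}=L^2g\begin{pmatrix}FZ/L&Z^2/L^2\\-F^2&-FZ/L\end{pmatrix}[\xi].$$
Here $L^2g\to\ell^2$ in $L^1(ds)$, while $F\to1$ and $Z/L\to s$ boundedly for $s<0$. By Gronwall's inequality, $[\xi]$ converges to a solution $(h_1,h_2)$ of the limit system. Then $f=h_1+sh_2$ satisfies $f'=h_2$ and $f''=-\ell^2f$.
\end{proof}

Assume $\omega L\to\ell<\infty$. With a cap, $\xi(-L)=-\kappa$ and $\xi'(-L)=-\beta\kappa\tanh L$. Hence $[\xi](-L)=-2\kappa L((1,1)+o(1))$, and the lemma gives
\begin{equation}\label{eq:cap}
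[\xi](0)=-2\kappa L\Big(\Big(\frac{\sin\ell}\ell,\cos\ell\Big)+o(1)\Big),
\end{equation}
where $\sin\ell/\ell$ means $1$ if $\ell=0$.

Without a cap, $|\xi|\le C\kappa$ on $(-\infty,-L]$. Integrating \eqref{eq:xi} from $-\infty$ gives $|\xi-\kappa|+|\xi'|\le C\kappa(\delta+e^{-2L})$ there. As $\delta L\to0$, we obtain $[\xi](-L)=\kappa((1,0)+o(1))$ and
\begin{equation}\label{eq:nocap}
[\xi](0)=\kappa\big((\cos\ell,-\ell\sin\ell)+o(1)\big).
\end{equation}

\begin{proposition}\label{prop:twocaps}
If $u$ is stable and $v\to P_2$, then both hemispheres have a cap, and their parameters satisfy $\omega L^\pm\to\pi/2$.
\end{proposition}

\begin{proof}
For functions of $t$, inequality \eqref{eq:stabS} reads
$$\omega^2\int y^{p-2}\varphi^2\,dt\le\int\Big(\varphi'^2+\frac14\sech^2t\,\varphi^2\Big)dt.$$
Take $\varphi=f(t/L)$ with $f\in C_c^\infty(-1,0)$. By property (2) we get $\limsup\omega L\le\pi$. Without a cap, $f$ need not vanish at $-1$, since it can be extended by a constant. Then $\limsup\omega L\le\pi/2$.

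After reflecting the upper hemisphere, the data at $t=0$ satisfy
$$A^+=A^-,\qquad B^+=-B^-.$$
By \eqref{eq:cap} and \eqref{eq:nocap}, $-\log|(A^\pm,B^\pm)|=\beta L^\pm+O(\log L^\pm)$. Hence $L^+/L^-\to1$, and both hemispheres have the same $\ell$.

Suppose that exactly one hemisphere has a cap. Then $\ell\le\pi/2$. The first component of $[\xi](0)/|[\xi](0)|$ has a negative limit by \eqref{eq:cap} and a non-negative limit by \eqref{eq:nocap}. This is impossible.

Suppose that neither has a cap. If $\ell>0$, then \eqref{eq:nocap} gives $B^\pm<0$. If $\ell=0$, then Lemma \ref{lem:transfer} gives $\xi=\kappa(F+o(1))$ uniformly on $(-\infty,0]$, and by \eqref{eq:g}
$$B(0)=-\int_{-\infty}^0gF\xi\,dt=-\kappa\big(\omega^2L+o(\delta L)\big)<0.$$
Either way we contradict $B^+=-B^-$.

So there are two caps. Now $B^+=-B^-$ and \eqref{eq:cap} force $\cos\ell=0$, and $\ell\le\pi$.
\end{proof}

\subsection{The double cone}
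Let $\xi_L$ correspond to $y_L$, and let $\mathcal I=[\pi/(4\omega),3\pi/(4\omega)]$.

\begin{proposition}\label{prop:U}
For small $\delta$, the function $L\mapsto\xi_L(0)$ is strictly decreasing on $\mathcal I$, and exactly one $L\in\mathcal I$ satisfies $\xi_L'(0)=0$. For this $L$,
\begin{equation}\label{eq:sharp}
\Big|L-\frac\pi{2\omega}\Big|\le C,\qquad|y_L-1|\le Ce^{-\tau}\quad(0\le\tau\le L).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to verify each estimate along sequences $\delta\to0$, $L\in\mathcal I$, $\omega L\to\ell$.

\medskip\noindent{\bf Step 1: Existence.} By \eqref{eq:AB0} and \eqref{eq:cap}, we have $\xi(0)>0$ and $\xi'(0)=4\kappa(\cos\ell+o(1))$. So $\xi_L'(0)$ changes sign on $\mathcal I$.

\medskip\noindent{\bf Step 2: Monotonicity.} The function $\zeta=\partial_L\xi$ solves \eqref{eq:xi} with $Q(y)$ replaced by $\omega^2y^{p-2}$. Lemmas \ref{lem:shoot} and \ref{lem:transfer}, with $t_0=1-L$, give
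$$[\zeta](0)=4\kappa L\Big(\Big(\frac{\sin\ell}\ell,\cos\ell\Big)+o(1)\Big).$$
Thus $\zeta(0)<0$, which is the first claim.

The same lemmas give $|[\xi]|+|[\zeta]|\le C\kappa L$ on $[t_0,0]$. Hence $|\xi'|+|\zeta'|\le C\kappa(1+Le^{-2|t|})$. Since $Le^{-2|t|}\le\tau+1$, integration yields
$$|\xi|+|\zeta|\le C\kappa\tau\qquad(1\le\tau\le L).$$
In particular $|y-1|\le C\tau e^{-\beta\tau}$ there, which proves the second part of \eqref{eq:sharp}.

The Wronskian $W=\zeta'\xi-\zeta\xi'$ equals $(-4+o(1))\kappa^2$ at $t_0$, and
$$|W'|=|Q(y)-\omega^2y^{p-2}|\,|\xi\zeta|\le C\delta\kappa^2\tau^2e^{-\tau}.$$
So $W(0)<0$. This means that $\xi_L'(0)/\xi_L(0)$ is strictly decreasing in $L$, and its zero is unique.

\medskip\noindent{\bf Step 3: The value of $L$.} The function $f=F+\cos\omega t-1$ is even, and
$$f''+(6\sech^2t+g)f=\omega^2(F-1)+6\sech^2t\,(\cos\omega t-1)+(g-\omega^2)f.$$
The right side is bounded by $C\delta(1+t^2)e^{-2|t|}+C\delta(1+\tau^{-1/2})e^{-\tau}$. Multiply by $\xi$ and integrate over $(-L,0)$. Using $\xi'(0)=0$ and $|\xi|\le C\kappa(1+\tau)$, we obtain
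$$|f'\xi-f\xi'|(-L)\le C\kappa\delta L\le C\kappa\omega.$$
At $-L$ we have $f'=O(\omega)$, $f=\cos\omega L+O(\omega)$, $\xi=-\kappa$ and $\xi'=-\beta\kappa\tanh L$. Hence $\cos\omega L=O(\omega)$.
\end{proof}

For this value of $L$ we extend $y_L$ evenly in $t$, and by zero to $|t|\ge L$. This defines the cone $U$. The function $U^{1/\beta}$ is Lipschitz because $(y^{1/\beta})'=k/\beta$ near $-L$. The zero set is $\{\rho\le|x|\sin\theta_p\}$, with $\sin\theta_p=\sech L$.

\section{Minimality of the double cone}

For $a>0$ and $h\ge-a$ put
$$D(a,h)=a^p+pa^{p-1}h-(a+h)^p\ge0.$$
This function is homogeneous of degree $p$. For $h\ge0$ it increases in $h$ and decreases in $a$. We have
\begin{align}
D(a,h)&\le(1-p)a^{p-2}h^2&&(h\ge-a),\label{eq:D1}\\
D(a,h)&\le\tfrac p2(1-p)a^{p-2}h^2&&(h\ge0),\label{eq:D2}\\
D(a,h)&\le(1-p)a^{p-1}h\log(1+h/a)&&(h\ge0).\label{eq:D3}
\end{align}
The first follows from $(1+s)^p\ge(1+s)(1-(1-p)s)$, the second from Taylor's formula, and the third from $D\le h(a^{p-1}-(a+h)^{p-1})$.

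\begin{proposition}\label{prop:min}
For small $\delta$, the cone $U$ is minimizing.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: Reduction to a meridian.} The function $U$ is $C^1$, its gradient vanishes on $K$, and $\Delta U=\beta(\beta-1)U^{p-1}\chi_\Omega\in L^2_{\rm loc}$. So if $\varphi\in H^1(\R^3)$ has compact support and $U+\varphi\ge0$, then in any ball containing the support
\begin{equation}\label{eq:expand}
E(U+\varphi)-E(U)=\int|\nabla\varphi|^2+\beta^2\int_K\varphi^p-\beta^2\int_\Omega D(U,\varphi).
\end{equation}
We apply Hardy's inequality $\int(\partial_r\varphi)^2\ge\frac14\int\varphi^2/r^2$, discard the derivative around the axis, and rescale each sphere to $S$. It then suffices to show that
$$J(\varphi)=\int_{-\infty}^0\Big(\varphi'^2+\sech^2t\,\Big[\frac{\varphi^2}4+\beta^2\varphi^p\chi_{\{t<-L\}}-\beta^2D(U,\varphi)\chi_{\{t>-L\}}\Big]\Big)dt$$
is non-negative for every $\varphi\in H^1_{\rm loc}(-\infty,0]$ with $\varphi\ge-U$. Since $J(\varphi)=J(\varphi^+)+J(-\varphi^-)$, we may assume that $\varphi$ has a sign.

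From now on $\varphi$ is written as a function of $\tau=t+L$. By \eqref{eq:D1} and \eqref{eq:D2},
\begin{equation}\label{eq:pot}
\beta^2\sech^2t\,D(U,\varphi)\le\begin{cases}\frac2p\,\omega^2y^{p-2}\varphi^2&\text{if }\varphi\le0,\\ \omega^2y^{p-2}\varphi^2&\text{if }\varphi\ge0.\end{cases}
\end{equation}
On $[L-1,L]$ this is at most $C\delta\varphi^2$, while $\frac14\sech^2t\ge\frac1{10}$. So this interval contributes at least $c_0\varphi(L-1)^2$ to $J$, for an absolute constant $c_0>0$.

By \eqref{eq:sharp} and Lemma \ref{lem:shoot}(1), there is $C_1\ge1$ such that
$$L\le\frac\pi{2\omega}+C_1,\qquad y^{p-2}\le1+C_1e^{-\tau}\quad(\tau\ge1).$$
Fix $M\ge2C_1+1/c_0$ with $C_1e^{-M}\le1/10$. Constants may now depend on $M$. On $[M,L-1]$ we use the inequality
\begin{equation}\label{eq:picone}
\int_M^{L-1}\big(\varphi'^2+(m'+m^2)\varphi^2\big)\ge\Big[m\varphi^2\Big]_M^{L-1},
\end{equation}
which holds for every $C^1$ function $m$ because the difference is $\int(\varphi'-m\varphi)^2$.

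\medskip\noindent{\bf Step 2: The case $\varphi\le0$.} Here $\varphi=0$ for $\tau\le0$. On $[0,M]$ we have $y^{p-2}\le C\tau^{-2}$. By the one-dimensional Hardy inequality, this interval contributes at least $\frac12\int_0^M\varphi'^2\ge\varphi(M)^2/(2M)$.

On $[M,L-1]$ we have $\frac2py^{p-2}\le\frac94$. Take $m=\frac32\omega\cot(\frac32\omega\tau+\frac\pi8)$. Then $m'+m^2=-\frac94\omega^2$, and $|m|\le C\omega$ because $\omega L\to\pi/2$. By \eqref{eq:picone}, this interval contributes at least $-C\omega(\varphi(M)^2+\varphi(L-1)^2)$. The three contributions have a non-negative sum for small $\omega$.

\medskip\noindent{\bf Step 3: The case $\varphi\ge0$, away from the cap.} Now $\varphi$ need not vanish on the cap, and the precise bound on $L$ is essential. Take
$$m=-\omega\tan\Theta,\qquad\Theta(\tau)=\omega+\omega\int_M^\tau(1+C_1e^{-s})\,ds.$$
Then $\Theta(L-1)\le\frac\pi2-\omega(M-2C_1)$, so $m(L-1)\ge-1/(M-2C_1)\ge-c_0$. Moreover $m(M)\le-\omega^2$ and $m'+m^2\le-\omega^2(1+C_1e^{-\tau})$. By \eqref{eq:pot} and \eqref{eq:picone}, the whole interval $[M,L]$ contributes at least $\omega^2\varphi(M)^2$.

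\medskip\noindent{\bf Step 4: The case $\varphi\ge0$, near the cap.} On $[-1,M]$ the function $\sech^2t$ is comparable to $\kappa^{2-p}$, and $U\ge c\kappa\tau^\beta$ on $[0,M]$. Writing $\varphi=\kappa f$ and dividing by $\kappa^2$, we are left with proving
\begin{equation}\label{eq:goal}
\int_{-1}^Mf'^2+c\int_{-1}^0f^p+\omega^2f(M)^2\ge C\int_0^MD(c\tau^\beta,f).
\end{equation}
Let $h=f(0)$ and $\gamma=p+1/\beta=1+p/2$. By monotonicity, $D(a,f)\le D(a,2|f-h|)+D(a,2h)$. For the first term, \eqref{eq:D2} and Hardy's inequality give
$$\int_0^MD(c\tau^\beta,2|f-h|)\le C\delta\int_0^Mf'^2.$$
For the second we substitute $\tau=h^{1/\beta}s$, and use \eqref{eq:D3} for $s\le1$ and \eqref{eq:D2} for $s\ge1$:
\begin{equation}\label{eq:layer}
\int_0^\infty D(c\tau^\beta,2h)\,d\tau=h^\gamma\int_0^\infty D(cs^\beta,2)\,ds\le C\delta h^\gamma.
\end{equation}

We turn to the left side of \eqref{eq:goal}. Clearly $\frac12\int_0^Mf'^2+\omega^2f(M)^2\ge c\delta h^2$. If $h>0$, put $s=\min(1,h^{1/\beta})$. Either $f\ge h/2$ on $[-s,0]$, or $\int_{-s}^0f'^2\ge h^2/(4s)\ge sh^p/4$. In both cases
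$$\int_{-1}^0(f'^2+cf^p)\ge csh^p=c\min(h^p,h^\gamma).$$
Thus, for small $\delta$, \eqref{eq:goal} follows from
$$c\min(h^p,h^\gamma)+c\delta h^2\ge C\delta h^\gamma.$$
Since $\gamma<3/2$, the second term on the left suffices when $h\ge h_0$, with $h_0$ independent of $\delta$. When $h\le h_0$, the first term suffices for small $\delta$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that along a sequence $\delta\to0$ there are stable cones which are not rotations of $(x_1^+)^\beta$, of $|x_1|^\beta$, of the radial solution or of $U$. By Lemma \ref{lem:basic}, (O1) and Lemma \ref{lem:conc}, after a rotation $v$ converges to $\frac12(x_1^+)^2$, $P_1$, $P_2$ or $P_3$. Proposition \ref{prop:rigid} leaves only $P_2$.

By Propositions \ref{prop:sym} and \ref{prop:twocaps}, the cones are then axially symmetric and have two caps, with $L^\pm\in\mathcal I$. At the equator,
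$$\xi_{L^+}(0)=\xi_{L^-}(0),\qquad\xi_{L^+}'(0)=-\xi_{L^-}'(0).$$
By Proposition \ref{prop:U}, the first equality gives $L^+=L^-$, and the second then gives $u=U$. This contradiction proves that the list of stable cones is complete.

It remains to decide which of the four cones are minimizing. For the half-space solution this is classical \cite{AP}, and for $U$ it is Proposition \ref{prop:min}. Identity \eqref{eq:expand} holds for the other two cones as well. For the radial solution, \eqref{eq:D1} gives $\beta^2D\le4\omega^2\varphi^2/|x|^2$, so Hardy's inequality recovers its minimality, first proved in \cite{SY1}.

For $|x_1|^\beta$ the zero set has measure zero. Take $\varphi=h\chi$, with $h>0$ and a fixed cutoff $\chi\ge0$ equal to $1$ near the origin. The substitution used in \eqref{eq:layer} shows that the right side of \eqref{eq:expand} is at most $Ch^2-c(p)h^{1+p/2}$ for small $h$. This is negative when $h$ is small enough, so $|x_1|^\beta$ is not minimizing.

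Finally, $\sin\theta_p=\sech L$ and $\omega=\beta\sqrt{1-p}$. Thus \eqref{eq:sharp} gives $L=\pi/(4\sqrt{1-p})+O(1)$, which is the stated bound on $\theta_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The blow-ups at $x_0$ form a non-empty connected set of minimizing cones, being the limit set of a continuous precompact family of rescalings. The rotations of the three cones form three disjoint compact sets. Hence all blow-ups at $x_0$ are of the same type.

By uniform convergence and non-degeneracy \cite{AP}, the rescalings are eventually positive on compact subsets of the positivity set of the blow-up, and zero on compact subsets of the interior of its zero set. This gives the densities, and shows that $x_0$ is an isolated zero in the radial case. The remaining assertions follow from the theorem that flat free boundaries are $C^1$ \cite{AP,DS}. We apply it at $x_0$ in the half-space case, and to the rescalings along the two circles $S\cap\partial\{U>0\}$ in the third case. The three cones themselves show that each case occurs.
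\end{proof}

\end{document}
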